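\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\TT{\mathbb{T}}
\newcommand\PP{\mathbb{P}}
\newcommand\EE{\mathbb{E}}
\newcommand\cA{\mathcal{A}}
\newcommand\cF{\mathcal{F}}
\newcommand\cG{\mathcal{G}}
\newcommand\cP{\mathcal{P}}
\newcommand\bp{\mathbf{p}}
\newcommand\bw{\mathbf{w}}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\newcommand\vs{\varsigma}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\begin{center}
\textbf{\Large Positive Lyapunov Exponent of the Weakly Damped}

\vskip 0.2cm
\textbf{\Large Stochastic Sine-Gordon Equation}

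\vskip 0.8cm
\begin{minipage}[c]{12.5cm}
\noindent\textbf{Abstract}: We prove that weak damping makes the stochastic sine-Gordon equation chaotic. The equation is posed on an interval with Neumann boundary condition and additive space-time white noise. For every length, diffusion coefficient and noise strength, its top Lyapunov exponent under the Gibbs measure is asymptotic to an explicit positive multiple of $\alpha^{2/3}$ as the damping $\alpha$ tends to zero. Every fixed nonzero infinitesimal perturbation grows almost surely at this rate. For $\alpha\ge2$ the exponent is nonpositive. The main tool is a non-concentration estimate for the infinite-dimensional linearized flow which is uniform in the time horizon.
\end{minipage}
\end{center}

\section{Introduction}

Fix $L>0$ and a probability space $(\Omega,\cF,\PP)$ carrying a cylindrical Wiener process $W$ on $L^2(0,L)$. We study the equation
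\begin{equation}\label{main}
du_t+\alpha\,du+(-Ku_{xx}+\sin u)\,dt=f\,dt+\sigma\,dW\quad\text{in }(0,L)\times\RR^+
\end{equation}
with the boundary condition
\begin{equation}\label{bc}
u_x=0\quad\text{at }x=0\text{ and }x=L.
\end{equation}
Here $\alpha,K,\sigma>0$, and $f\in L^2(0,L)$ has mean zero. With $u$ taken modulo $2\pi$, this problem has an ergodic Gibbs measure $\mu$ of full support. We start the solution from $\mu$ and write $M(t)$ for the solution operator on $E=H^1\times L^2$ of the linearized equation
\[
\xi_{tt}+\alpha\xi_t-K\xi_{xx}+(\cos u)\xi=0 .
\]
The top Lyapunov exponent is the almost surely constant limit
\[
\lambda=\lim_{t\to\infty}t^{-1}\log\|M(t)\|_{E\to E}.
\]

Equation \eqref{main} models a long Josephson junction with thermal fluctuations. Chaos in damped and driven sine-Gordon equations has been seen numerically for decades (see, e.g., \cite{BFLT}). The rigorous theory has mostly established the opposite behavior. In particular, Shen, Zhou and Shen \cite{SZS} considered the Neumann problem with finite-dimensional noise. They showed that for large $\alpha$ and $K$ the random attractor is a horizontal curve, that is, a Lipschitz graph over the constants, and that a rotation number exists. This excludes chaos under strong damping. Later work established unique ergodicity or mixing for several stochastic sine-Gordon equations \cite{GMR,LLSW,Se}, but these properties do not determine the sign of $\lambda$.

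Our aim is to decide whether chaos occurs under weak damping. We prove the following.

\begin{itemize}
\item[(1)] For all $K,L,\sigma$ and $f$ as above,
\begin{equation}\label{asym}
\lim_{\alpha\to0}\frac{\lambda}{\alpha^{2/3}}=\frac{4\gamma_0\sqrt K}{(L\sigma^4)^{1/3}},\qquad
\gamma_0=\frac{6^{1/3}\sqrt\pi}{2\,\Gamma(1/6)}=0.2893\ldots
\end{equation}
In particular $\lambda>0$ for all small $\alpha$ (Theorem \ref{thm-main}).

\item[(2)] For small $\alpha$, each nonzero vector of $E$ grows almost surely at the rate $\lambda$, and the nonlinear flow stretches the circle of phase shifts of the initial state exponentially (Corollary \ref{cor-main}).

\item[(3)] If $\alpha\ge2$, then $\lambda\le0$ (Theorem \ref{thm-strong}).
\end{itemize}

Thus lowering the damping produces a transition to chaos, whatever the other parameters are. By (2), the mechanism of \cite{SZS}, in which horizontal curves stay horizontal, fails at small damping.

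The closest earlier results are finite-dimensional. The constant $\gamma_0$ belongs to the nilpotent system of Pinsky and Wihstutz \cite{PW} and was computed in \cite{AX}. Baxendale and Goukasian \cite{BG} and Baxendale \cite{Ba} used it to obtain sharp asymptotics for noisy oscillators with one degree of freedom. Bedrossian, Blumenthal and Punshon-Smith \cite{BBP} proved positivity for a class of weakly damped stochastic differential equations, and \cite{BP} treats Galerkin truncations of the Navier--Stokes equations. Hairer and Stacy \cite{HS} obtained sharp asymptotics of transverse exponents for such truncations. For stochastic partial differential equations, positivity is known for the finite-dimensional motion of fluid particles \cite{BBP2}, while the lower bounds of \cite{HPRY} for infinite-dimensional linearizations do not give positivity. We know of no earlier published proof of a positive exponent, under a fully supported stationary measure, for an untruncated nonlinear partial differential equation with additive noise.

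The proof has two parts. For small $\alpha$ the temperature $\sigma^2/2\alpha$ is high and $\cos u$ oscillates rapidly. Over times somewhat longer than $\alpha^{-2/3}$, the spatial mean $p$ of $\xi$ then behaves like a solution of $\ddot p=c\alpha\dot Bp$, with $B$ a Brownian motion. The same equation governs the separation of particles in a random force field \cite{WM}. This gives growth over a finite time.

Finite-time growth does not in general bound $\lambda$ from below, since an expanded vector may later be turned into a contracting direction \cite{Ki}. In finite dimensions this is excluded by hypoellipticity \cite{BBP} or by a Wiener chaos expansion \cite{HS}. Here there are infinitely many directions, all equally weakly damped. We perturb the path $u$ inside one short time window, leaving its past and future unchanged. The resulting derivatives of the entire future evolution are controlled by a single random norm, and Gaussian integration by parts gives a non-concentration estimate independent of the time horizon (Theorem \ref{thm-nc}). Consecutive periods of growth can then be joined at a cost of only $O(\log(1/\alpha))$ each. Comparing a function of Gaussian variables with its derivatives is an idea used for polynomials by Kane \cite{Ka}. The function space we use is of the type employed for one-dimensional wave maps in \cite{KT}.

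Section 2 recalls two facts about linear cocycles, and Section 3 sets up the equation. Section 4 estimates the oscillation of $\cos u$. Section 5 treats finite times, and Section 6 proves the non-concentration estimate. Results (1) and (2) are proved in Section 7, and (3) in Section 8.

\section{General Linear Cocycles}

This section records the two known results on Lyapunov exponents that we need.

\begin{theorem}\label{met}
Let $\theta$ be an ergodic measure-preserving map of a probability space. Let $A(\omega)$ be a strongly measurable family of bounded operators on a separable Hilbert space, with $\log\|A\|$ integrable. Put $A_n=A(\theta^{n-1}\omega)\cdots A(\omega)$.
\begin{itemize}
\item[(1)] Almost surely $n^{-1}\log\|A_n\|$ converges to
$\lambda=\lim_n n^{-1}\EE\log\|A_n\|=\inf_n n^{-1}\EE\log\|A_n\|$.
\item[(2)] Suppose that each $A(\omega)$ is a compact perturbation of a fixed operator with spectral radius less than $e^\lambda$. Then almost surely there is a closed proper subspace such that $n^{-1}\log\|A_nX\|\to\lambda$ for all $X$ outside it.
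\end{itemize}
\end{theorem}
\begin{proof}
Part (1) is Kingman's theorem. Part (2) is contained in the multiplicative ergodic theorem for quasi-compact cocycles \cite{GQ}.
\end{proof}

\begin{lemma}[\cite{AX,PW}]\label{pw}
There is a smooth function $\Psi(p,q)$ on $\RR^2\setminus\{0\}$ such that
\[
\Psi(cp,cq)=\Psi(p,q)+\log|c|\quad(c\ne0),\qquad q\Psi_p+\tfrac12p^2\Psi_{qq}=\gamma_0 .
\]
\end{lemma}
\begin{proof}
The function
\[
\psi(z)=2\int_0^\infty(z+t-\gamma_0)e^{-2t(z+t/2)^2-t^3/6}\,dt
\]
solves $\frac12\psi'-z^2\psi+z=\gamma_0$. Hence $\Psi=\log|p|+\int_0^{q/p}\psi$ has both properties for $p\ne0$. At $+\infty$ and $-\infty$, $\psi$ has the same termwise differentiable expansion in powers of $1/z$, beginning with $1/z$. Moreover $\lim_{R\to\infty}\int_{-R}^R\psi$ is a multiple of $\int_0^\infty(t/2-\gamma_0)t^{-1/2}e^{-t^3/6}dt=0$. So $\Psi$ extends smoothly across $p=0$.
\end{proof}

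\section{Basic Settings}

In this section we normalize the equation and introduce its stationary solution. Let $\omega_0=\pi\sqrt K/L$. In the variables $\pi x/L$ and $\omega_0t$, problem \eqref{main}--\eqref{bc} becomes the Neumann problem
\begin{equation}\label{norm}
u_{tt}+\alpha u_t-u_{xx}+\beta\sin u=f+\sigma\dot W,\qquad 0<x<\pi,
\end{equation}
where $\beta=\omega_0^{-2}$ and
\begin{equation}\label{scale}
(\alpha,\sigma^2,f,\lambda)\quad\text{now stand for}\quad
\Big(\frac{\alpha}{\omega_0},\frac{\pi\sigma^2}{L\omega_0^3},\frac f{\omega_0^2},\frac\lambda{\omega_0}\Big).
\end{equation}
We work with \eqref{norm} from now on.

Let $e_j$, $j\ge0$, be the normalized functions $\cos jx$ in $L^2=L^2(0,\pi)$. Write $\la\cdot,\cdot\ra$ and $\|\cdot\|$ for the inner product and norm of $L^2$, and $\la j\ra=(1+j^2)^{1/2}$. A bar denotes the spatial mean. The spaces $H^\vs$ are defined by cosine series, and $E^\vs=H^\vs\times H^{\vs-1}$, so that $E=E^1$. Let $S(t)$ be the group generated by $u_{tt}+\alpha u_t-u_{xx}=0$. For $t\geq0$ its norm on each $E^\vs$ is at most $C(1+t)$.

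The stochastic convolution is continuous in $E^0$, and the sine is Lipschitz on $L^2$. Hence \eqref{norm} has a unique mild solution $U_t=(u,u_t)(t)$ for each $U_0\in E^0$, constructed pathwise. It commutes with translation by $(2\pi,0)$, and we regard it as a Markov process on $E^0/(2\pi,0)\ZZ$.

Put $\Theta=\sigma^2/(2\alpha)$, and let $u_*$ be the mean-zero Neumann solution of $-u_*''=f$. Let $\mu_0$ be the law of
\[
\Big(u_*+\theta+\sqrt\Theta\sum_{j\ge1}j^{-1}b_je_j,\ \ \sqrt\Theta\sum_{j\ge0}b_j'e_j\Big),
\]
where $\theta$ is uniform on $\TT=\RR/2\pi\ZZ$, the $b_j,b_j'$ are standard Gaussian, and all are independent. The Gibbs measure is the probability measure
\[
d\mu\propto\exp\Big(\frac\beta\Theta\int_0^\pi\cos u\,dx\Big)d\mu_0 .
\]
Note that $\mu\le C\mu_0$, uniformly for bounded $\alpha$.

\begin{lemma}
The measure $\mu$ is invariant, and it is ergodic for the time-$t$ transition kernel for every $t>0$.
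\end{lemma}
\begin{proof}
If $\beta=0$, the modes are independent linear Langevin processes. Then $\mu_0$ is invariant and the law of every solution converges weakly to it, so $\mu_0$ is ergodic.

For $\beta>0$, replace $\sin u$ by $P_N\sin P_Nu$, where $P_N$ projects onto the modes $j\le N$. These modes form a finite-dimensional Langevin system and the others are linear. So the measure with $\cos P_Nu$ in place of $\cos u$ is invariant. As $N\to\infty$, the densities converge boundedly and the solutions converge by Gronwall's inequality. Hence $\mu$ is invariant.

By Girsanov's theorem the transition probabilities are equivalent to those for $\beta=0$. As $\mu$ and $\mu_0$ are equivalent, the two kernels have the same invariant sets.
\end{proof}

From now on $U_0$ has law $\mu$ and is independent of $W$, and $(\cF_t)$ is the filtration they generate. Put
\[
V=\beta\cos u,\qquad \cP=\partial_t^2+\alpha\partial_t-\partial_x^2+V .
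\]
Let $M(t',t)$ be the solution operator of $\cP\xi=0$ from time $t$ to time $t'$, and $M(t)=M(t,0)$. Then $M(t)$ is the derivative of $U_0\mapsto U_t$ along $E$. Since $|V|\le\beta$, Theorem \ref{met}(1) applies on $E^\vs$ for $0\le\vs\le1$, and on $E$ it defines $\lambda$.

For $z=(r,x)\in\Pi=[0,\infty)\times[0,\pi]$, write $z+t=(r+t,x)$. Let $y(z;U)$ be the value at time $r$ and position $x$ of the solution of \eqref{norm} with $\beta=\sigma=0$ and data $U$. Define
\[
G_z=\sum_{j\ge0}g_j(r)e_j(x)e_j,\qquad \nu(z)=\sigma^2\int_0^r\|G_{(s,x)}\|^2ds,
\]
where $g_j''+\alpha g_j'+j^2g_j=0$, $g_j(0)=0$ and $g_j'(0)=1$. The mild formulation gives
\begin{equation}\label{mild}
y(z;U_t)=y(z+t;U_0)+\int_0^t\la G_{z+t-s},\sigma\,dW_s-\beta\sin u(s)\,ds\ra .
\end{equation}
For $\alpha\le1$ we have $g_0\ge1/2$ on $[1,\infty)$, and
\begin{equation}\label{green}
|g_j(r)|\le C(1+r)/\la j\ra,\qquad e^{-\nu(z)/2}\le Ce^{-cr}.
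\end{equation}

In Sections 4--7, $\alpha$ is sufficiently small, $\ell=\log(1/\alpha)$, and $C,c>0$ do not depend on $\alpha$. We write $\|\cdot\|_{(m)}$ for the norm of $L^m(\PP)$.

\section{Oscillation of the Potential}

In this section we show that averages of $V$ are small and that $\bar V$ acts like a white noise.

\begin{theorem}\label{thm-osc}
There is $\eta=\eta(\alpha)$ with $\eta^3\sim64\beta^2\alpha^2/(\pi\sigma^4)$ as $\alpha\to0$, such that the following hold for all $m\ge1$.
\begin{itemize}
\item[(1)] For deterministic functions $\phi$ with $|\phi|\le1$, and $T\le\alpha^{-3/4}$,
\[
\Big\|\int_0^\pi\phi(x)V(0,x)\,dx\Big\|_{(m)}\le C_m\sqrt\alpha,\qquad
\Big\|\int_0^T\!\!\int_0^\pi\phi(t,x)V\,dx\,dt\Big\|_{(m)}\le C_m\alpha\sqrt{1+T}.
\]
\item[(2)] Let $\alpha^{-1/2}\le\Delta\le\alpha^{-1/2}+1$, $h=\eta\Delta$ and $Y=-\eta^{-1}\int_0^\Delta\bar V\,dt$. Then $\|Y\|_{(m)}\le C_m\sqrt h$ and
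\[
\EE\big|\EE[Y|\cF_0]\big|+\EE\big|\EE[Y^2|\cF_0]-h\big|\le C\alpha^{0.01}h .
\]
\end{itemize}
\end{theorem}

Note that $\eta\asymp\alpha^{2/3}$ and $h\asymp\alpha^{1/6}$. We prepare the proof with Gaussian estimates. Let $\EE_0$ denote integration with respect to $\mu_0$. Write $y(z)=y(z;U)$, and let $y^0$ be the solution with the same data and no damping. By d'Alembert's formula,
\[
y^0(z)=u_*(x)+\Phi(r+x)+\Phi(r-x),
\]
where under $\mu_0$ the derivative $\Phi'$ is a $2\pi$-periodic white noise of intensity $\Theta/2$.

\begin{lemma}\label{lem-match}
Let $z_k=(r_k,x_k)$ and $z_k'=(r_k',x_k')$, $1\le k\le m$, lie in $\Pi$, with $0\le t,r_k,r_k'\le\alpha^{-1/10}$. Put $\Sigma=\sum_k(y(z_k+t)-y(z_k'+t))$, and define $\Sigma^0$ likewise from $y^0$. Let $d$ be the least total length of a matching in $\TT$ between the $2m$ points $r_k\pm x_k$ and the $2m$ points $r_k'\pm x_k'$. Then
\begin{equation}\label{char}
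|\EE_0e^{i\Sigma}|\le C_me^{-\Theta d/8},\qquad
|\EE_0e^{i\Sigma}-\EE_0e^{i\Sigma^0}|\le C_m\alpha^{0.3}e^{-\Theta d/8}.
\end{equation}
If $m=1$, then $d$ may be replaced by $2|z_1-z_1'|_\infty$. If moreover $0<x_1<\pi$ and $z_1'$ is close enough to $z_1$, then $\operatorname{Var}\Sigma^0=\Theta|z_1-z_1'|_\infty$.
\end{lemma}
\begin{proof}
Up to a constant, $\Sigma^0=\int_\TT\mathsf n\,\Phi'$. Here $\mathsf n$ is the periodized sum of the signed indicators of the intervals from $t+r_k'\pm x_k'$ to $t+r_k\pm x_k$. Since $\mathsf n$ is integer valued,
\[
\operatorname{Var}\Sigma^0=\frac\Theta2\int_\TT\mathsf n^2\ge\frac\Theta2\int_\TT|\mathsf n|\ge\frac\Theta2d .
\]
The last inequality is Kantorovich duality, as $\mathsf n'$ is the difference of the two counting measures. If $m=1$, the two intervals either have the same orientation or are disjoint modulo $2\pi$. Then $\int|\mathsf n|=2|z_1-z_1'|_\infty$. For nearby interior points they are disjoint, and $\mathsf n^2=|\mathsf n|$.

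Comparing the damped and undamped evolutions mode by mode gives $\EE_0|y(z)-y^0(z)|^2\le C\Theta\alpha^2(1+r)^4$. So $\Sigma$ and $\Sigma^0$ are Gaussian variables with equal means whose standard deviations differ by at most $C_m\alpha^{0.3}$. This implies \eqref{char}.
\end{proof}

The image of the measure $e^{-cr}dz$ under $z\mapsto(r+x,r-x)\in\TT^2$ has bounded density. Summing over all matchings, we get
\begin{equation}\label{intd}
\sup_{z_1,\dots,z_m}\int_{\Pi^m}e^{-\Theta d/8}\prod_ke^{-cr_k'}dz_k'\le C_m\alpha^{2m}.
\end{equation}

\begin{corollary}\label{cor-mom}
Let $U=(u,u_t)$ have law $\mu$, and let $\phi$ be deterministic.
\begin{itemize}
\item[(1)] If $|\phi(z)|\le e^{-cr}$, then $\|\int_\Pi\phi e^{iy}\|_{(m)}\le C_m\alpha$.
\item[(2)] If $|\phi(z,z')|\le e^{-c(r+r')}$ and $0\le t\le\alpha^{-1/10}$, then
$\|\iint\phi\, e^{i(y(z+t)\pm y(z'+t))}\|_{(2)}\le C\alpha^2$.
\item[(3)] If $|\phi(x)|\le1$, then $\|\int_0^\pi\phi e^{iu}dx\|_{(m)}\le C_m\sqrt\alpha$.
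\item[(4)] If a random $\Lambda\in L^2$ satisfies $\|\la\Lambda,e_j\ra\|_{(2m)}\le A/\la j\ra$ for all $j$, then $\|\la\Lambda,\sin u\ra\|_{(m)}\le C_mA\sqrt\alpha\,\ell$.
\end{itemize}
\end{corollary}
\begin{proof}
In (1)--(3) we may replace $\mu$ by $\mu_0$. In (1) and (2), times larger than $\alpha^{-1/10}$ contribute less than any power of $\alpha$. For the remaining part, expand an even absolute moment and use \eqref{char} and \eqref{intd}.

Under $\mu_0$, $u-u_*$ has the increments of a Brownian motion of intensity $\Theta$. The same argument, now matching $m$ points with $m$ points, bounds the moment of order $2m$ in (3) by $C_m\alpha^m$.

For (4), expand in the basis $e_j$. Use (3) and H\"older's inequality for $j\le1/\alpha$. Use the Cauchy--Schwarz inequality and $\|\sin u\|\le\sqrt\pi$ for the rest.
\end{proof}

\begin{lemma}\label{lem-mart}
Let $\phi$ be deterministic with $|\phi|\le1$ on $\Pi$, and put
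\[
\Lambda_t=i\int_\Pi\phi(z+t)e^{-\nu(z)/2}e^{iy(z;U_t)}G_z\,dz .
\]
Then $\big\|\|\Lambda_t\|\big\|_{(m)}\le C_m\alpha$ and
\[
\int_0^T\!\!\int_0^\pi\phi e^{iu}\,dx\,dt=\sigma\int_0^T\la\Lambda_t,dW_t\ra+\mathcal R,\qquad
\|\mathcal R\|_{(m)}\le C_m(\alpha+T\alpha^{3/2}\ell).
\]
\end{lemma}
\begin{proof}
Fix $z=(r,x)$, and for $t\le r$ let $\mathcal E_t=\exp(iy(z-t;U_t)-\nu(z-t)/2)$. By \eqref{mild} and It\^o's formula,
\[
d\mathcal E_t=i\mathcal E_t\la G_{z-t},\sigma\,dW_t-\beta\sin u\,dt\ra,\qquad \mathcal E_r=e^{iu(r,x)} .
\]
Integrate over $0\le t\le\min(r,T)$ and then against $\phi(z)dz$. The stochastic Fubini theorem applies by \eqref{green}. With $H_t=\int_\Pi\phi(z+t)e^{-\nu(z)/2}e^{iy(z;U_t)}dz$, we obtain the identity with
\[
\mathcal R=H_0-H_T-\beta\int_0^T\la\Lambda_t,\sin u\ra\,dt .
\]
By stationarity, \eqref{green} and Corollary \ref{cor-mom}(1), we have $\|H_t\|_{(m)}\le C_m\alpha$ and $\|\la\Lambda_t,e_j\ra\|_{(m)}\le C_m\alpha/\la j\ra$. Now apply Corollary \ref{cor-mom}(4).
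\end{proof}

For $\phi=1/\pi$, the real part of this martingale has quadratic variation $\int Q(U_t)dt$, where $Q=\operatorname{Re}(Q_--Q_+)$ and
\[
Q_\pm=\iint_{\Pi^2}\mathcal K(z,z')e^{i(y(z)\pm y(z'))},\qquad
\mathcal K(z,z')=\frac{\sigma^2}{2\pi^2}e^{-(\nu(z)+\nu(z'))/2}\la G_z,G_{z'}\ra .
\]
By \eqref{green}, $|\mathcal K|\le Ce^{-c(r+r')}$. Let $D=\EE_0Q$.

\begin{lemma}\label{lem-lln}
We have $D\sim64\alpha^2/(\pi\sigma^4)$ as $\alpha\to0$, and
\[
\EE\big|\EE[Q(U_t)|\cF_0]-D\big|\le C\alpha^{2.01}\qquad\text{for }t\ge\alpha^{-1/10}.
\]
\end{lemma}
\begin{proof}
Since $\theta$ is uniform, $\EE_0Q_+=0$. In $\EE_0Q_-$, discard times larger than $\alpha^{-1/10}$ and substitute $z'=z+\zeta/\Theta$. As $\alpha\to0$, $\mathcal K$ converges locally uniformly to the continuous kernel $\mathcal K_0$ defined with $\alpha=0$. Since $\mathcal K_0(z,z)=(2\pi^2)^{-1}e^{-\nu}\partial_r\nu$, Lemma \ref{lem-match} with $m=1$ and dominated convergence give
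\[
\Theta^2D\to\int_{\RR^2}e^{-|\zeta|_\infty/2}d\zeta\int_\Pi\mathcal K_0(z,z)\,dz=32\cdot\frac1{2\pi}.
\]
This is the first claim.

By stationarity and the tower property, it suffices to prove the second claim for $t=\alpha^{-1/10}$. For $0\le s\le t$ define
\[
Q_\pm^s=\iint\mathcal K\,e^{-\nu_\pm^s/2}e^{i(y(z+s)\pm y(z'+s))},\qquad
\nu_\pm^s=\sigma^2\int_0^s\|G_{z+s'}\pm G_{z'+s'}\|^2ds' .
\]
As in Lemma \ref{lem-mart}, It\^o's formula for $s\mapsto Q_\pm^{t-s}(U_s)$ gives
\[
Q_\pm(U_t)=Q_\pm^t(U_0)+\int_0^t\la\Lambda_s^\pm,\sigma\,dW_s-\beta\sin u\,ds\ra .
\]
Here $\Lambda_s^\pm$ is the integral $Q_\pm^{t-s}(U_s)$ with the extra factor $i(G_{z+t-s}\pm G_{z'+t-s})$. Corollary \ref{cor-mom}(2) gives $\|\la\Lambda_s^\pm,e_j\ra\|_{(2)}\le Ct\alpha^2/\la j\ra$. By Corollary \ref{cor-mom}(4),
\[
\EE\big|\EE[Q_\pm(U_t)|\cF_0]-Q_\pm^t(U_0)\big|\le Ct^2\alpha^{5/2}\ell=C\alpha^{2.3}\ell .
\]
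The same identity with $\beta=0$ shows that $\EE_0Q_\pm^t=\EE_0Q_\pm$. So it remains to bound the variance of $Q_\pm^t$ under $\mu_0$ by $C\alpha^{4.02}$.

The mode $j=0$ gives $\nu_+^t\ge ct$, so $Q_+^t$ is smaller than any power of $\alpha$. For $r,r'\le t$, the modes $j=0$ and $j=1$ give
\[
\nu_-^t\ge ct\big(|r-r'|^2+|\cos x-\cos x'|^2\big)\ge ct\big(|r-r'|^2+|x-x'|^4\big).
\]
Up to an error smaller than any power of $\alpha$, we may thus restrict $Q_-^t$ to $r,r'\le t$ and $|z-z'|_\infty\le\alpha^{0.02}$.

The variance of the restricted integral is an integral over two such pairs $(z_1,z_1')$ and $(z_2,z_2')$. By \eqref{char}, the covariance in the integrand is at most $Ce^{-\Theta d/8}$, with $d$ taken for $m=2$. Replacing $y$ by $y^0$ changes it by at most $C\alpha^{0.3}e^{-\Theta d/8}$. For $y^0$ it vanishes, by independence of white noise on disjoint arcs, unless one of $r_1\pm x_1$ is within $4\alpha^{0.02}$ of one of $r_2\pm x_2$ in $\TT$. Such $(z_1,z_2)$ have measure $O(\alpha^{0.02})$ for the weight $e^{-c(r_1+r_2)}$. By \eqref{intd}, the variance is at most $C\alpha^4(\alpha^{0.3}+\alpha^{0.02})$.
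\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-osc}]
Part (1) follows from Corollary \ref{cor-mom}(3), Lemma \ref{lem-mart} and the Burkholder--Davis--Gundy inequality.

Set $\eta=(\beta^2D)^{1/3}$. By Lemma \ref{lem-mart}, $Y=Y'+Y''$ with
\[
\EE[Y'|\cF_0]=0,\qquad \|Y'\|_{(m)}\le C_m\sqrt h,\qquad \|Y''\|_{(m)}\le C_m\alpha^{1/3}\ell .
\]
Moreover
\[
\EE[Y'^2|\cF_0]-h=\beta^2\eta^{-2}\int_0^\Delta\big(\EE[Q(U_t)|\cF_0]-D\big)dt .
\]
The times $t\le\alpha^{-1/10}$ contribute $O(\alpha^{0.4}h)$ in $L^1(\PP)$. By Lemma \ref{lem-lln}, the others contribute $O(\alpha^{0.01}h)$. This proves (2).
\end{proof}

\section{Growth over Finite Times}

In this section we reduce $\cP\xi=0$ to a product of $2\times2$ matrices on intervals of length at most $T_*=\alpha^{-0.672}$. Throughout, $\kappa\in(0,0.01)$ is fixed and $\Delta,h$ are as in Theorem \ref{thm-osc}. Given a deterministic $t_0\ge0$, put
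\[
t_k=t_0+k\Delta,\qquad Y_k=-\frac1\eta\int_{t_k}^{t_{k+1}}\bar V\,dt,\qquad
B_k=\begin{pmatrix}1&h\\Y_k&1+hY_k\end{pmatrix}\in SL_2(\RR).
\]

\begin{lemma}\label{lem-rec}
There is $\delta\in(0,1/300]$, depending only on $\kappa$, with the following property. Let $nh\le\alpha^{-\delta}$, and let $\bp_k\in\RR^2$ be $\cF_{t_k}$-measurable, with $\bp_0\ne0$. Outside an event of probability at most $\alpha^\delta$, for every $n'\le n$ the condition
\begin{equation}\label{rec}
|\bp_{k+1}-B_k\bp_k|\le\alpha^{0.05}h|\bp_k|\qquad(0\le k<n')
\end{equation}
implies
\begin{equation}\label{rate}
\Big|\log\frac{|\bp_l|}{|\bp_k|}-\gamma_0h(l-k)\Big|\le\kappa\big(h(l-k)+\ell\big)\qquad(0\le k\le l\le n').
\end{equation}
\end{lemma}
\begin{proof}
Let $\hat Y_k=Y_k1_{\{|Y_k|\le\alpha^{0.08}\}}$. Since $\|Y_k\|_{(m)}\le C_m\alpha^{1/12}$ for all $m$, we have $\hat Y_k=Y_k$ for all $k<n$ outside an event of probability $O(\alpha)$. For the same reason, the estimates of Theorem \ref{thm-osc}(2) hold for $\hat Y_k$. Hence, outside a further event of probability $C\alpha^{0.01-\delta}$,
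\begin{equation}\label{pred}
\sum_{k<n}\Big(\big|\EE[\hat Y_k|\cF_{t_k}]\big|+\big|\EE[\hat Y_k^2|\cF_{t_k}]-h\big|\Big)\le1 .
\end{equation}
We discard both events. Under \eqref{rec}, Taylor's formula and Lemma \ref{pw} give
\[
\Psi(\bp_{k+1})-\Psi(\bp_k)=\gamma_0h+d_k+O(\alpha^{0.05}h),
\]
where
\[
d_k=(p\Psi_q)(\bp_k)\,\hat Y_k+\tfrac12(p^2\Psi_{qq})(\bp_k)\,(\hat Y_k^2-h).
\]
The two coefficients are bounded by homogeneity. We define $d_k$ by this formula on all of $\Omega$, with $d_k=0$ if $\bp_k=0$.

The martingale $\mathcal M_l=\sum_{k<l}(d_k-\EE[d_k|\cF_{t_k}])$ has increments bounded by $1$. Under \eqref{pred}, it differs from $\sum_{k<l}d_k$ by $O(1)$, and
\[
\la\mathcal M\ra_l-\la\mathcal M\ra_k\le C_1(h(l-k)+1)
\]
with an absolute constant $C_1$. Let $\kappa'=\kappa/(4+4C_1)$. The processes $\exp(\pm\kappa'\mathcal M-\kappa'^2\la\mathcal M\ra)$ are supermartingales. So for each $k$, outside an event of probability $2\alpha^{\kappa'^2}$,
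\[
|\mathcal M_l-\mathcal M_k|\le\kappa'(\la\mathcal M\ra_l-\la\mathcal M\ra_k)+\kappa'\ell\qquad\text{for all }l\ge k.
\]
Apply this to the $O(\alpha^{-\delta})$ multiples $k\le n$ of $\lfloor1/h\rfloor$. Comparing any other $k$ with the preceding multiple, we get
\[
|\mathcal M_l-\mathcal M_k|\le\kappa'C_1(h(l-k)+4)+2\kappa'\ell\qquad(k\le l\le n).
\]
As $\Psi(\bp)-\log|\bp|$ is bounded, \eqref{rate} follows. For $\delta=\frac13\min(\kappa'^2,0.01)$, the discarded events have total probability at most $\alpha^\delta$.
\end{proof}

Fix this $\delta$, and put
\[
\epsilon=\delta/10,\qquad \vs=\tfrac12+\epsilon/20 .
\]
From here on, constants may depend on $\kappa$. For a solution of $\cP\xi=0$ write
\[
p=\bar\xi,\quad q=\dot p/\eta,\quad \bp=(p,q),\quad w=\xi-p,\quad \bw=(w,w_t),\quad \tilde w=S(-t)\bw .
\]
On mean-zero data, $S(\pm t)$ is uniformly bounded for $0\le t\le T_*$. The equation reads
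\[
\ddot p+\alpha\dot p=-\overline{V\xi},\qquad \dot{\tilde w}=S(-t)\big(0,\overline{V\xi}-V\xi\big).
\]
Separating the contributions of $p$ and $\tilde w$, we write it as
\begin{equation}\label{sys}
\ddot p+\alpha\dot p=\dot I_0p+\dot I_1\tilde w,\qquad \dot{\tilde w}=\dot I_2p+\dot I_3\tilde w .
\end{equation}
Here the $I_i(t)$ are linear operators with $I_i(0)=0$, and $\dot I_0=-\bar V$. In what follows, $\bw$ and $\tilde w$ are measured in $E^\vs$.

\begin{definition}
The path $u$ is {\rm regular} if, for $0\le t\le t'\le T_*$ and $0\le i\le3$,
\[
\int_t^{t+1}\|V(s)\|_{H^\vs\to H^{\vs-1}}ds\le\alpha^{1/2-\epsilon},\qquad
\|I_i(t')-I_i(t)\|\le\alpha^{1-\epsilon}\sqrt{1+t'-t}.
\]
\end{definition}

\begin{lemma}\label{lem-reg}
The path is regular with probability at least $1-\alpha^4$.
\end{lemma}
\begin{proof}
Use orthonormal bases made of single modes. A matrix entry of $I_i(t')-I_i(t)$ from mode $k$ to mode $j$ has the form
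\[
\la j\ra^{\vs-1}\la k\ra^{-\vs}\int_t^{t'}\!\!\int_0^\pi\phi V\,dx\,ds,
\]
with $\phi$ deterministic and uniformly bounded. We have
\[
\sum_{j\le\alpha^{-10}}\sum_k\la j\ra^{2\vs-2}\la k\ra^{-2\vs}\le C\alpha^{-\epsilon}.
\]
By Theorem \ref{thm-osc}(1), the Hilbert--Schmidt norm of the part $j\le\alpha^{-10}$ is at most $C_m\alpha^{1-\epsilon/2}\sqrt{1+t'-t}$ in $L^m(\PP)$. Since $|V|\le\beta$, the part $j>\alpha^{-10}$ has operator norm at most $C\alpha^4(t'-t)$. In the same way, $\|V(s)\|_{H^\vs\to H^{\vs-1}}$ is at most $C_m\alpha^{1/2-\epsilon/2}$ in $L^m(\PP)$.

Apply Markov's inequality with large $m$ to all $t,t'$ in a grid of mesh $\alpha$. Both quantities are uniformly Lipschitz in $t$ and $t'$, which covers the remaining times.
\end{proof}

\begin{lemma}\label{lem-det}
Suppose that the path is regular and $\cP\xi=0$ on $[t_0,T_*]$. Put
\[
\varrho(t)=\max\Big(\alpha^{-0.48}\|\bw(t_0)\|,\ \sup_{[t_0,t]}|\bp|\Big).
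\]
Then, for times in $[t_0,T_*]$:
\begin{itemize}
\item[(1)] $\|\bw(t)\|\le C\alpha^{0.48}\varrho(t)$.
\item[(2)] If $t\le t'$ and $h'=\eta(1+t'-t)\le1$, then $|\bp(t')-\bp(t)|\le C\alpha^{-\epsilon}\sqrt{h'}\,\varrho(t')$.
\item[(3)] $|\bp(t_{k+1})-B_k\bp(t_k)|\le\alpha^{0.08}h\,\varrho(t_k)$.
\end{itemize}
\end{lemma}
\begin{proof}
We use repeatedly the identity
\begin{equation}\label{parts}
\int_t^{t'}\dot IX\,ds=(I(t')-I(t))X(t)+\int_t^{t'}(I(t')-I(s))\dot X(s)\,ds .
\end{equation}
Let $w^*=\sup_{[t_0,t]}\|\tilde w\|$. On $[t_0,t]$ we have $|\dot p|\le\eta\varrho(t)$. By \eqref{sys}, the integral of $\|\dot{\tilde w}\|$ over a subinterval of length at most $1$ is at most $C\alpha^{1/2-\epsilon}(\varrho(t)+w^*)$. Applying \eqref{parts} to the second equation of \eqref{sys} gives
\[
w^*\le C\alpha^{0.48}\varrho(t)+C\alpha^{3/2-2\epsilon}T_*^{3/2}(\varrho(t)+w^*).
\]
As $\alpha^{3/2-2\epsilon}T_*^{3/2}\le\alpha^{0.49}$, this proves (1).

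By (1) and \eqref{parts} on unit intervals,
\[
\eta^{-1}\Big|\int_t^{t'}\dot I_1\tilde w\,ds\Big|\le C\eta^{-2}\alpha^{1.48-\epsilon}h'\varrho(t')\le\alpha^{0.13}h'\varrho(t').
\]
Also $\eta^{-1}|I_0(t')-I_0(s)|\le C\alpha^{-\epsilon}\sqrt{h'}$ for $s\in[t,t']$, and $\alpha\le\alpha^{0.13}\eta$. So the first equation of \eqref{sys} gives
\[
q(t')-q(t)=\eta^{-1}(I_0(t')-I_0(t))p(t)+O\big((\alpha^{-\epsilon}h'^{3/2}+\alpha^{0.13}h')\varrho(t')\big).
\]
Together with $\dot p=\eta q$, this proves (2).

By (2), $\varrho(t_{k+1})\le2\varrho(t_k)$ and
\[
p(t_{k+1})-p(t_k)=hq(t_k)+O(\alpha^{-\epsilon}h^{3/2}\varrho(t_k)).
\]
Finally $|hY_k|\le C\alpha^{-\epsilon}h^{3/2}$ and $\alpha^{-\epsilon}\sqrt h=o(\alpha^{0.08})$. This proves (3).
\end{proof}

\section{Non-concentration of the Linearized Flow}

In this section we show that growth achieved by time $t$ is unlikely to be lost at any later time. We keep the exponent $\vs>1/2$ of Section 5.

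Let $\cA$ be the Hilbert space of real functions $\phi(t,x)$ on $\TT^2$, even in $x$, with norm
\[
\|\phi\|_\cA^2=\sum_{j,k\in\ZZ}\la j+k\ra^2\la j-k\ra^2|\hat\phi(j,k)|^2 .
\]
This norm is equivalent to $\|\phi\|_{H^1}+\|\Box\phi\|_{L^2}$, where $\Box=\partial_t^2-\partial_x^2$.

\begin{lemma}\label{lem-alg}
\begin{itemize}
\item[(1)] The embedding $\cA\subset L^2(\TT^2)$ is Hilbert--Schmidt, and $\cA\subset C(\TT^2)$.
\item[(2)] For $a\in\cA^*$, the bilinear form $(v,\phi)\mapsto a(v\phi)$ has Hilbert--Schmidt norm at most $C\|a\|$. In particular $\|v\phi\|_\cA\le C\|v\|_\cA\|\phi\|_\cA$.
\item[(3)] If $\phi\in\cA$ and $\phi\ge1/2$, then $\|1/\phi\|_\cA\le C(1+\|\phi\|_\cA)^2$.
\end{itemize}
\end{lemma}
\begin{proof}
The weight $\mathsf m(j,k)=\la j+k\ra^{-2}\la j-k\ra^{-2}$ is summable, which gives (1). It satisfies $\mathsf m*\mathsf m\le C\mathsf m$, because $\la\cdot\ra^{-2}$ has this property on $\ZZ$. Extend $a$, with the same norm, to complex functions without the parity condition. The squared Hilbert--Schmidt norm in (2) is at most
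\[
\sum_{j,k}|a(e^{i(jt+kx)})|^2(\mathsf m*\mathsf m)(j,k)\le C\|a\|^2 .
\]
Part (3) follows from (1), (2) and the identity $\Box(1/\phi)=\phi^{-3}\Box(\phi^2)-3\phi^{-2}\Box\phi$.
\end{proof}

We fix a small $c_0>0$ and then a small $\tau\in(0,1)$, both independent of $\alpha$. Let
\[
\mathcal D=\{X\in E:\ \|X-(1,0)\|_{E^\vs}\le c_0,\ \|X\|_E\le\alpha^{-2}\}.
\]
If $\cP\xi=0$, then $\cP(\xi-1)=-V$. Since $H^\vs\subset L^\infty$, we can choose $c_0$ and $\tau$ so that data in $\mathcal D$ at time $t$ force $|\xi-1|\le1/2$ on $[t,t+\tau]$, for every potential with $|V|\le\beta$. We also take $\tau/c_0$ small.

Choose $\chi,\chi_1\in C_c^\infty(0,\tau)$ with values in $[0,1]$, such that $\chi=1$ on some interval and $\chi_1=1$ on the support of $\chi$. When we work in the window $[t,t+\tau]$, these functions are translated by $t$. Functions supported in the window are regarded as functions on $\TT^2$, even in $x$.

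Fix any horizon $t_\infty\ge t+\tau$. Let $\psi$ solve the adjoint equation $\cP^*\psi=0$ with $\psi=0$ and $\psi_t=-1/\pi$ at time $t_\infty$. If $\cP\zeta=F$ with zero data at time $t$, then $\bar\zeta(t_\infty)=\iint\psi F$. Define $a,b\in\cA^*$ by integrals over $[t,t+\tau]\times[0,\pi]$:
\[
a(\phi)=\iint\psi\,\chi\phi\sin u,\qquad b(\phi)=\iint\psi\,\chi^2\phi\cos u .
\]
Put
\[
N_t=(\|a\|^2+\|b\|^2)^{1/2}.
\]
We have $N_t>0$. Otherwise $\psi$ would vanish on a time interval, and hence identically.

\begin{theorem}\label{thm-nc}
Let $\cP\xi=0$ on $[t,t_\infty]$, with $\cF_t$-measurable data in $\mathcal D$ at time $t$. Then
\[
\PP\big(|\bar\xi(t_\infty)|\le\rho N_t\big)\le C\alpha^{-C}\rho^{1/6}\qquad\text{for all }\rho>0,
\]
where $C$ does not depend on $t$, $t_\infty$ or $\xi$.
\end{theorem}
\begin{proof}
Write $N=N_t$, and identify $\cA^*$ with $\cA$.

\emph{Step 1: perturbations of the path.} Define $\tilde W$ by
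\[
\sigma\,d\tilde W_s=\sigma\,dW_s-1_{[t,t+\tau]}(s)\beta\sin u\,ds .
\]
By Girsanov's theorem, under an equivalent measure $\tilde\PP$ this is a cylindrical Wiener process independent of $U_0$. The drift is bounded and lasts for time $\tau$, so $\PP(\cdot)\le C\tilde\PP(\cdot)^{1/2}$.

In terms of $\tilde W$, the equation for $u$ is linear inside the window. For $v\in\cA$ let
\[
Jv=\sigma^{-1}(\Box+\alpha\partial_t)(\chi v),\qquad \|Jv\|_{L^2}\le C\|v\|_\cA .
\]
Translating the white noise $\dot{\tilde W}$ by $Jv$ replaces the whole path $u$ by exactly $u+\chi v$. In particular, nothing changes outside the window. Let $D_v$ denote the corresponding derivative. All the quantities defined above are smooth in $v$.

Let $\Upsilon$ be a real functional of the path and $\mathsf v$ an $\cA$-valued one. Suppose that $\Upsilon$, $\|D\Upsilon\|$, $\|\mathsf v\|$ and $\|D\mathsf v\|_{HS}$ are bounded. Then
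\begin{equation}\label{ibp}
|\tilde\EE D_{\mathsf v}\Upsilon|\le C\sup|\Upsilon|\,\sup\big(\|\mathsf v\|_\cA+\|D\mathsf v\|_{HS}\big).
\end{equation}
Indeed, let $(v_i)$ be an orthonormal basis of $\cA$, and suppose first that $\mathsf v=\sum\mathsf v_iv_i$ is a finite sum. Gaussian integration by parts gives $\tilde\EE D_{\mathsf v}\Upsilon=\tilde\EE[\Upsilon\,\mathsf d]$, where $\mathsf d=\sum_i(\mathsf v_i\tilde W(Jv_i)-D_{v_i}\mathsf v_i)$. The usual divergence identity \cite[Section 1.3]{Nu} reads
\[
\tilde\EE\,\mathsf d^2=\tilde\EE\|J\mathsf v\|_{L^2}^2+\tilde\EE\sum_{i,j}D_{v_i}\mathsf v_j\,D_{v_j}\mathsf v_i .
\]
This proves \eqref{ibp} for finite sums. The general case follows by dominated convergence.

\emph{Step 2: the derivatives of $a$ and $b$.} For $F$ supported in the window, let $\cG F=\chi_1\zeta$, where $\cP\zeta=F$ with zero data at time $t$. By the energy estimate, $\cG:L^2\to\cA$ is bounded uniformly over all paths. Since $D_vV=-\beta\chi v\sin u$, we have $\cP D_v\zeta=\beta\chi v\zeta\sin u$ for fixed $F$. Therefore $D_v\iint\psi F=\beta a(v\,\cG F)$, and
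\begin{equation}\label{closed}
\begin{split}
(D_va)(\phi)&=b(v\phi)+\beta a\big(v\,\cG(\chi\phi\sin u)\big),\\
(D_vb)(\phi)&=-a(\chi^2v\phi)+\beta a\big(v\,\cG(\chi^2\phi\cos u)\big).
\end{split}
\end{equation}
The horizon enters this system only through $a$ and $b$ themselves. Lemma \ref{lem-alg}(2) gives
\begin{equation}\label{hs}
\|Da\|_{HS}+\|Db\|_{HS}\le CN,\qquad \|D\log N\|\le C .
\end{equation}

\emph{Step 3: the ratio $A=\|a\|/N$ is rarely small.} In the direction $v=1$, \eqref{closed} gives $D_1a=b+O(\|a\|)$ and $D_1b=O(\|a\|)$. Hence $A'=\la a,b\ra_\cA/N^2$ satisfies
\[
|A'|\le A,\qquad D_1A'=1+O(A).
\]
Consider a line of paths $u+s\chi$, $s\in\RR$. By \eqref{hs}, $A$ is uniformly Lipschitz in $s$. So there is $c>0$ such that $D_1A'\ge1/2$ throughout any interval of length $c$ which meets $\{A\le c\}$. For $\rho\le c$, the set $\{A\le\rho\}$ therefore has measure at most $4\rho$ in every interval of length $c$.

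Condition on $U_0$ and on the part of the noise orthogonal to $J1$. Then $s$ is Gaussian with variance $\|J1\|_{L^2}^{-2}\asymp1$. Consequently
\begin{equation}\label{Asmall}
\tilde\PP(A\le\rho)\le C\rho\qquad(\rho>0).
\end{equation}

\emph{Step 4: conclusion.} Let $\tilde\xi=1+\chi_1(\xi-1)$. Then $\tilde\xi\ge1/2$ and $\|\tilde\xi\|_\cA\le C\alpha^{-2}$. The data of $\xi$ are unaffected by the perturbations, so
\[
D_v\bar\xi(t_\infty)=\beta a(v\tilde\xi),\qquad D_v\tilde\xi=\beta\,\cG(\chi v\xi\sin u).
\]
By Lemma \ref{lem-alg}(1), $\|D\tilde\xi\|_{HS}\le C$. Take $\mathsf v=\tilde\xi^{-1}a/N$, the product being formed in $\cA$. By Lemma \ref{lem-alg} and \eqref{hs},
\[
\|\mathsf v\|_\cA+\|D\mathsf v\|_{HS}\le C\alpha^{-C}.
\]
For $g=\bar\xi(t_\infty)/N$ we have $D_{\mathsf v}g=\beta A^2-gD_{\mathsf v}\log N$. Choose a smooth odd function $\upsilon$ with $1_{[-\rho,\rho]}\le\upsilon'\le1_{[-2\rho,2\rho]}$. Applying \eqref{ibp} to $\Upsilon=\upsilon(g)$ gives
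\[
\tilde\EE\big[A^21_{\{|g|\le\rho\}}\big]\le C\alpha^{-C}\rho .
\]
Splitting according to whether $A\le\rho^{1/3}$ and using \eqref{Asmall}, we get $\tilde\PP(|g|\le\rho)\le C\alpha^{-C}\rho^{1/3}$. The theorem follows from Step 1.
\end{proof}

To iterate this theorem we need a solution which starts near $(1,0)$ and whose final mean is bounded by a multiple of $N_t$. Let $\vartheta$ be a fixed smooth function of time which increases from $0$ to $1$ within the interval where $\chi=1$. Put $F_0=\vartheta''+\alpha\vartheta'$. Let $P_R$ be the projection onto frequencies of size at most $R$ on $\TT^2$, and set
\[
F=\chi\sin u\;P_R(F_0\sin u)+\chi^2\cos u\;P_R(F_0\cos u).
\]
Then $F\to F_0$ in $L^2$ as $R\to\infty$. Take for $R$ the least positive integer $R_t$ such that $\|F-F_0\|_{L^2}\le\alpha^2$.

Let $\xi^t$ solve $\cP\xi^t=F$ with zero data at time $t$, and let $p^t$ be its spatial mean. Its data at any time $t'\ge t+\tau$ are $\cF_{t'}$-measurable. By the definition of $a$ and $b$,
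\begin{equation}\label{source}
|p^t(t_\infty)|\le CR_t^2N_t .
\end{equation}
Within a window, the mild formulation gives $\EE|u(z)-u(z')|^2\le C\alpha^{-1}|z-z'|$. Hence $\EE\|F_0e^{iu}\|_{H^{1/4}}^2\le C/\alpha$, and
\begin{equation}\label{Rtail}
\PP(R_t>R)\le C\alpha^{-5}R^{-1/2}.
\end{equation}

Call a pair $t<t'$ of multiples of $\tau$ \emph{admissible} if $p^t(t')\ne0$ and the data of $\xi^t/p^t(t')$ at time $t'$ lie in $\mathcal D$. We have
\begin{equation}\label{start}
\cP(\xi^t-\vartheta)=F-F_0-V\vartheta .
\end{equation}
So the data of $\xi^t$ at time $t+\tau$ are within $C(\tau+\alpha^2)$ of $(1,0)$ in $E$, with $C$ independent of $\tau$. Since $\tau/c_0$ is small,
\begin{equation}\label{onestep}
(t,t+\tau)\text{ is always admissible, and }p^t(t+\tau)\ge\tfrac12 .
\end{equation}

\begin{corollary}\label{cor-chain}
Let $T\le T_*$ and $T+\tau\le t_\infty$. There is a random variable $Z\ge0$ with $\|Z\|_{(2)}\le C\ell$, uniformly in $t_\infty$, such that
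\[
\log N_t\ge\log N_{t'}+\log|p^t(t')|-Z
\]
for all admissible pairs in $[0,T]$.
\end{corollary}
\begin{proof}
For each pair, apply Theorem \ref{thm-nc} at time $t'$ to $\xi^t/p^t(t')$, replacing its data by $(1,0)$ when the pair is not admissible. With \eqref{source}, this shows that outside an event of probability $C\alpha^{-C}\rho^{1/6}$, admissibility implies
\[
CR_t^2N_t\ge\rho\,|p^t(t')|\,N_{t'} .
\]
There are at most $\alpha^{-2}$ pairs. By \eqref{Rtail} and a union bound, the least possible $Z$ satisfies $\PP(Z>x)\le C\alpha^{-C}e^{-cx}$.
\end{proof}

\section{Positive Lyapunov Exponent}

In this section we combine the preceding estimates to prove the main result.

\begin{theorem}\label{thm-main}
As $\alpha\to0$, we have $\lambda/\eta\to\gamma_0$. Equivalently, the top Lyapunov exponent of \eqref{main}--\eqref{bc} satisfies \eqref{asym}.
\end{theorem}

\begin{corollary}\label{cor-main}
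Let $\alpha$ be sufficiently small.
\begin{itemize}
\item[(1)] For every $X\in E\setminus\{0\}$, almost surely $t^{-1}\log\|M(t)X\|_E\to\lambda>0$.
\item[(2)] Let $\mathcal L_t$ be the length, in the norm of $E$, of the image at time $t$ of the curve $\{U_0+(\theta,0):0\le\theta\le2\pi\}$. Then almost surely $\liminf_{t\to\infty}t^{-1}\log\mathcal L_t\ge\lambda$.
\end{itemize}
\end{corollary}

\begin{proof}[Proof of Theorem \ref{thm-main}]
The equivalence follows from \eqref{scale} and Theorem \ref{thm-osc}. Fix $\kappa\in(0,0.01)$. Let $\delta,\epsilon,\vs,\tau$ be as in Sections 5 and 6, and choose $\Delta$ to be a multiple of $\tau$.

\emph{Step 1: admissible pairs on a regular path.} Suppose that the path is regular, and let $t<t'\le T_*$ be multiples of $\tau$. By \eqref{start}, $\zeta=\xi^t-\vartheta$ satisfies $\|(\zeta,\zeta_t)\|_{E^\vs}\le C\alpha^{1/2-\epsilon}$ in the window. Its mean solves
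\[
\bar\zeta''+\alpha\bar\zeta'=\overline{F-F_0}+\dot I_0\vartheta-\overline{V\zeta}.
\]
By \eqref{parts} and regularity, $|\bar\zeta'(t+\tau)|\le C\alpha^{1-2\epsilon}=o(\eta)$. Thus Lemma \ref{lem-det} applies to $\xi^t$ with $t_0=t+\tau$, and
\[
\bp(t_0)=(1,0)+o(1),\qquad \varrho(t_0)=|\bp(t_0)| .
\]
By Lemma \ref{lem-det}(1), the data of $\xi^t$ at time $t'$ are within $C\alpha^{0.48}\varrho(t')$ of $(p^t(t'),0)$ in $E^\vs$. By Duhamel's formula, their norm in $E$ is at most $CT_*^2\varrho(t')$. Therefore
\begin{equation}\label{adm}
|p^t(t')|\ge\alpha^{0.4}\varrho(t')\quad\Longrightarrow\quad(t,t')\text{ is admissible}.
\end{equation}
Together with Lemma \ref{lem-det}(2), this gives
\begin{equation}\label{short}
t'-t\le\alpha^{3\epsilon}/\eta\quad\Longrightarrow\quad(t,t')\text{ is admissible and }p^t(t')\ge\tfrac12 .
\end{equation}

\emph{Step 2: the gain over one block.} Let $n=\lfloor\alpha^{-\delta}/h\rfloor$, $t_0=\tau$ and $T=t_n$. Then $T\le T_*$. Apply Lemma \ref{lem-rec} to the vectors $\bp_k=\bp(t_k)$ of the solution $\xi^0$. Call the path \emph{good} if it is regular and lies outside the exceptional event of that lemma.

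On a good path, we claim that
\begin{equation}\label{nodrop}
|\bp_k|\ge\alpha^{0.03}\varrho(t_k)\qquad(0\le k\le n).
\end{equation}
This holds for $k=0$. If it holds for all $k<n'$, then Lemma \ref{lem-det}(3) gives \eqref{rec}. By \eqref{rate} and Lemma \ref{lem-det}(2),
\[
|\bp_{n'}|\ge\alpha^\kappa\max_{k\le n'}|\bp_k|\ge\tfrac12\alpha^\kappa\varrho(t_{n'}),
\]
and \eqref{nodrop} follows by induction.

Thus \eqref{rec} and \eqref{rate} hold with $n'=n$. The first component of \eqref{rec} shows that $|p^0(t_k)|\ge h|\bp_{n-1}|/4$ for $k=n-1$ or $k=n$. For this $k$, the pair $(0,t_k)$ is admissible by \eqref{nodrop} and \eqref{adm}. If $k=n-1$, then \eqref{short} applies to $(t_k,T)$. So Corollary \ref{cor-chain} and \eqref{rate} give, on a good path,
\[
\log(N_0/N_T)\ge(\gamma_0-\kappa)nh-C\ell-2Z .
\]
On any regular path we can cross $[0,T]$ by the steps \eqref{short}, which gives
\[
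\log(N_0/N_T)\ge-C\alpha^{-3\epsilon}nh\,(Z+1).
\]
On any path at all, the steps \eqref{onestep} give $\log(N_0/N_T)\ge-CT(Z+1)$.

The second bound is needed with probability at most $\alpha^\delta$, and the third with probability at most $\alpha^4$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{block}
\begin{split}
\EE\log\frac{N_0}{N_T}&\ge(1-2\alpha^\delta)(\gamma_0-\kappa)nh-C\ell\big(1+\alpha^{\delta/2-3\epsilon}nh+\alpha^2T\big)\\
&\ge(\gamma_0-2\kappa)\eta T .
\end{split}
\end{equation}
Here we used $\delta/2-3\epsilon=\delta/5$ and $nh\sim\eta T\sim\alpha^{-\delta}$. The smallness required of $\alpha$ does not depend on $t_\infty$.

\emph{Step 3: the lower bound.} Take $t_\infty=mT+\tau$. By stationarity, \eqref{block} holds for each block $[jT,(j+1)T]$ with $0\le j<m$. By \eqref{source}, \eqref{Rtail} and \eqref{onestep}, $\EE\log N_{mT}\ge-C\ell$. Also $N_0\le C\|M(t_\infty,\tau)\|_{E\to E}$. Summing over the blocks, we obtain
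\[
\EE\log\|M(mT)\|_{E\to E}\ge(\gamma_0-2\kappa)\eta\,mT-C\ell .
\]
Letting $m\to\infty$ gives $\lambda\ge(\gamma_0-2\kappa)\eta$.

\emph{Step 4: the upper bound.} Give $E^\vs$ the equivalent norm
\[
\|X\|_*=\max(|\bp|,\alpha^{-0.48}\|\bw\|).
\]
Now let $t_0=0$ and $n=\lfloor\ell/(20h)\rfloor$. Put $\mathsf B_k=B_{k-1}\cdots B_0$ and $\Xi=\max_{k\le n}\|\mathsf B_k\|$. Apply Lemma \ref{lem-rec} to both columns of $\mathsf B_k$. Outside an event of probability $2\alpha^\delta$,
\[
\Xi\le2e^{(\gamma_0+22\kappa)nh}\le\alpha^{-0.03}.
\]
Suppose in addition that the path is regular, and consider any solution with $\|X\|_*\le1$ at time $0$. Since $\|\mathsf B_k^{-1}\|=\|\mathsf B_k\|$, variation of constants and Lemma \ref{lem-det}(2), (3) give
\[
\varrho(t_n)\le C\Xi+C\Xi^2\alpha^{0.08}nh\,\varrho(t_n).
\]
The last term can be absorbed. By Lemma \ref{lem-det}(1), $\|M(t_n)\|_*\le C\Xi$.

On any regular path, $\varrho$ at most doubles in time $\alpha^{3\epsilon}/\eta$, so $\log\|M(t_n)\|_*\le C\alpha^{-3\epsilon}nh$. On any path at all, $\log\|M(t_n)\|_*\le Ct_n$. Hence
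\[
\EE\log\|M(t_n)\|_*\le(\gamma_0+23\kappa)\eta\,t_n .
\]
By Theorem \ref{met}(1), the top exponent on $E^\vs$ is at most $(\gamma_0+23\kappa)\eta$. Duhamel's formula gives
\[
\|M(t)\|_{E\to E}\le C(1+t)^2\sup_{s\le t}\|M(s)\|_{E^\vs\to E^\vs},
\]
so the same bound holds for $\lambda$. Since $\kappa$ is arbitrary, the theorem is proved.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-main}]
Take $\alpha$ so small that $\lambda>0$ and $\alpha^2<4\beta$, and let $T=8\pi$. The operator $M(1)-S(1)$ is compact on $E$, and $S(1)$ has spectral radius $1$. Apply Theorem \ref{met}(2) to the cocycle after time $T$. For almost every path there is then a nonzero $\mathfrak l\in E^*$ such that all data at time $T$ outside $\ker\mathfrak l$ grow at the rate $\lambda$.

Suppose that (1) fails on an event $\Omega'$ of positive probability. Remove the nonlinearity on $[0,T]$ by Girsanov's theorem, as in the proof of Theorem \ref{thm-nc}. Choose linearly independent $v_1,v_2,\ldots\in C_c^\infty((0,T)\times(0,\pi))$ with dense span in $L^2$. By Fubini's theorem, almost every path $u$ in $\Omega'$ has the following property: for each $m$, the path $u+\sum_{i\le m}s_iv_i$ lies in $\Omega'$ for a set of $s\in\RR^m$ of positive Lebesgue measure.

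Fix such a $u$ and its functional $\mathfrak l$. The perturbed paths agree with $u$ after time $T$. So the analytic function $s\mapsto\mathfrak l(M(T)X)$ vanishes on a set of positive measure, and hence identically. The vector $M(T)X$ is continuous under bounded almost everywhere convergence of $V$. By density, $\mathfrak l(M(T)X)=0$ for every measurable potential with $|V|\le\beta$.

Differentiate this identity at the constant potential $V=\alpha^2/4$. We get $\xi\psi=0$ on $(0,T)\times(0,\pi)$, where $\xi$ is the solution with data $X$ and $\psi$ is the adjoint solution determined by $\mathfrak l$. Both are nonzero. For this potential,
\[
\xi=e^{-\alpha t/2}\big(\Phi(t+x)+\Phi(t-x)\big),\qquad
\psi=e^{\alpha t/2}\big(\Phi^*(t+x)+\Phi^*(t-x)\big),
\]
where $\Phi$ is continuous, $\Phi^*\in L^2_{\rm loc}$, and both have $2\pi$-periodic derivatives. Thus
\[
(\Phi(r)+\Phi(r'))(\Phi^*(r)+\Phi^*(r'))=0\quad\text{for a.e. }r,r'\in(0,T)\text{ with }|r-r'|<2\pi .
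\]
Taking $r,r'$ in a short interval where $\Phi\ne0$ shows that $\Phi^*=0$ there. So $\Phi\Phi^*=0$ almost everywhere on $(0,T)$. Since $\xi\ne0$, we can pick a typical $r\in(2\pi,5\pi)$ with $\Phi(r)\ne0$ and $\Phi^*(r)=0$. The identity becomes $\Phi(r)\Phi^*(r')=0$ for almost every $r'$ with $|r-r'|<2\pi$. Hence $\Phi^*\equiv0$, a contradiction. This proves (1).

For (2), we have $\mathcal L_t=\int_0^{2\pi}\|M^\theta(t)(1,0)\|_E\,d\theta$, where $M^\theta$ is the linearization along the solution starting from $U_0+(\theta,0)$. The law of this initial state is equivalent to $\mu$. By (1) and Fubini's theorem, almost surely the integrand grows at the rate $\lambda$ for almost every $\theta$. Fatou's lemma gives (2).
\end{proof}

\begin{remark}\rm
By the ergodic theorem, $\bar u(t)/t\to0$ almost surely for every $\alpha$. So $\mu$-almost all solutions have the same rotation number, even in the chaotic regime.
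\end{remark}

\begin{remark}\rm
The mean-zero condition on $f$ provides the explicit stationary measure. Space-time white noise also allows the path to be perturbed inside a single window. Our proof does not cover a force with nonzero mean, or the finite-dimensional noise of \cite{SZS}.
\end{remark}

\section{Strong Damping}

In this section we complete the picture with a short argument based on the classical maximum principle for the one-dimensional wave operator \cite[Chapter 4]{PrW}. Constants may now depend on $\alpha$.

\begin{theorem}\label{thm-strong}
If $\alpha\ge2$ in \eqref{main}, then $\lambda\le0$.
\end{theorem}
\begin{proof}
In \eqref{norm} the hypothesis reads $\alpha^2\ge4\beta$. If $\cP\xi=0$, then $\zeta=e^{\alpha t/2}\xi$ solves $\Box\zeta=(\alpha^2/4-V)\zeta$. Both the coefficient and the Neumann Green function of $\Box$ are nonnegative. By Picard iteration, $\zeta$ is the image under a positive operator of the free wave with the same data.

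For the solution $\xi_1$ with data $(1,0)$, this free wave is $1+\alpha t/2$. For data $X$ with $\|X\|_E\le1$, it is bounded by $C(1+t)$. Hence $\xi_1\ge0$ and $|\xi|\le C\xi_1$.

Now $\xi_1$ is the derivative of $u$ under the shift $U_0\mapsto U_0+(\theta,0)$, so its average over $0\le\theta\le2\pi$ equals $1$. Since $\mu_0$ is invariant under these shifts and $\mu\le C\mu_0$, we get
\[
\EE\sup_{\|X\|_E\le1}\|\xi(t)\|_{L^1}\le C .
\]
Apply Duhamel's formula first in $E^0$, using $L^1\subset H^{-1}$, and then in $E$. This gives $\EE\|M(t)\|_{E\to E}\le C(1+t)^4$. Jensen's inequality yields $\lambda\le0$.
\end{proof}

\end{document}
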